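\documentclass{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\XX}{\mathbb X}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bs}{\backslash}
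\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Sup-Norms on Hyperbolic Manifolds and Spheres]{Sup-Norms of Hecke--Maass Forms on Hyperbolic Manifolds and Spheres of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F72, 11F55, 11E12}
\keywords{Sup-norm problem, orthogonal groups, Kneser neighbors}

\begin{abstract}
We prove a power saving over the local bound for the sup-norm of Hecke--Maass forms on the compact congruence hyperbolic manifolds attached to quadratic forms, in every dimension. The same bound holds for Hecke eigenfunctions on spheres. The saving is explicit and depends only on the dimension. As a consequence, we improve Sogge's $L^p$-bounds for these forms.
\end{abstract}
\maketitle

\section{Introduction}

The sup-norm of a Laplace eigenfunction is a basic measure of its concentration. On an arithmetic manifold, joint eigenfunctions of the Laplacian and the Hecke operators should be smaller, by a power of the eigenvalue, than local analysis can show. Proving this is known as the sup-norm problem \cite{Sar04}. It was solved by Iwaniec and Sarnak for arithmetic surfaces \cite{IS95}. Their amplification method was extended to hyperbolic $3$-manifolds \cite{BHM16}, to spheres of dimension $2$ and $3$ \cite{Van97,BMi13} and to $\mathrm{PGL}(n)$ \cite{BMa16}. Marshall \cite{Mar14} treated a large class of groups that are quasi-split over $\RR$. This condition excludes $\SO(n,1)$ for $n\geq4$. In these dimensions there is the logarithmic saving of B\'erard \cite{Ber77}, but to our knowledge no power saving was known, either on hyperbolic manifolds or on spheres.

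We treat here all dimensions $n\geq2$. Let $F\subseteq\RR$ be a totally real number field with ring of integers $\cO$, and let $V$ be an anisotropic quadratic space over $F$ of dimension $N=n+1$. Suppose that $V_\RR=V\otimes_F\RR$ has signature $(n,1)$ or $(n+1,0)$ and that $V$ is positive definite at the other real places. Accordingly, let $\XX\subseteq V_\RR$ be the two-sheeted hyperboloid $\ip xx=-1$ or the sphere $\ip xx=1$. For $G=\SO(V)$ and a compact open subgroup $K\subseteq G(\Af)$, put
$$Y=G(F)\bs\bigl(\XX\times G(\Af)/K\bigr).$$
This is a finite union of compact quotients of hyperbolic $n$-space or of the $n$-sphere. For even $n$, every compact arithmetic hyperbolic manifold is commensurable with one of these quotients.

Fix a lattice $L\subseteq V$ and a finite set of primes $S$, containing those above $2$, such that $L_\fp$ is self-dual for $\fp\notin S$ and $K=K_S\prod_{\fp\notin S}\SO(L_\fp)$. The component $g_\fp$ of $g\in G(\Af)/K$ at $\fp\notin S$ is then a self-dual lattice in $V_\fp$. We write $g[M]$ for the element obtained by replacing $g_\fp$ with another self-dual lattice $M$, and $\ell(g_\fp,M)$ for the length of the module $g_\fp/(g_\fp\cap M)$. The Hecke operators are
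$$T_{\fp,j}\phi(x,g)=\sum_{\ell(g_\fp,M)=j}\phi(x,g[M]).$$
They are self-adjoint on $L^2(Y)$. A \emph{Hecke--Maass form of frequency $t$} is a function $\phi$ on $Y$ with $\|\phi\|_2=1$ and $\Delta\phi=-t^2\phi$ that is an eigenfunction of all $T_{\fp,j}$ with $\fp\notin S$. The local bound is
\begin{equation}\label{eq local bound}
\|\phi\|_\infty\ll t^{(n-1)/2}.
\end{equation}
It holds without the Hecke condition, and zonal spherical harmonics attain it. We call a point $[x,g]\in Y$ \emph{rational} if $x$ is a real multiple of a vector of $V$.

\begin{theorem}\label{thm main}
Let $n\geq2$ and let $\phi$ be a Hecke--Maass form on $Y$ of frequency $t\geq2$.
\begin{enumerate}
\item We have
$$\|\phi\|_\infty\ll t^{\frac{n-1}2-\delta_n},\qquad
\delta_n=\begin{cases}\dfrac1{4(n+2)^2}&\text{if $n$ is odd},\\[2ex]\dfrac1{20(n+2)^2}&\text{if $n$ is even}.\end{cases}$$
\item If $y\in Y$ is a rational point, then
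$$\phi(y)\ll_y t^{\frac{n-1}2-\frac1{20}}(\log t)^{1/2}.$$
\end{enumerate}
The implicit constants may depend on $V$, $K$ and $S$, but not on $\phi$.
\end{theorem}

No temperedness hypothesis is made on $\phi$. For $n=2$ and $n=3$, the works cited above give better exponents in their settings. In the other direction, Rudnick and Sarnak \cite{RS94} and Donnelly \cite{Don07} showed that theta lifts have power growth at rational points. For hyperbolic manifolds of odd dimension, Brumley and Marshall \cite[Theorem 2.1]{BrM23} found Hecke--Maass forms with $\|\phi\|_\infty\gg t^{(n-2)/2-\epsilon}$. So the saving in part (1) cannot exceed $1/2$ in general, however large $n$ is.

The obstacle for $n\geq4$ is the size of the stabilizers. Let $q$ be the norm of $\fp$. The operator $T_{\fp,1}$ has about $q^{n-1}$ terms, and a tempered eigenvalue is $O(q^{(n-1)/2})$. At a rational point, about $q^{n-2}$ of these terms fall in a fixed finite subset of $Y$. This exceeds the eigenvalue as soon as $n\geq4$. Large subgroups cause a similar difficulty in the work of Shem-Tov and Silberman on quantum limits \cite{SS24}. Our strategy is to use only the Hecke translates that move away from the stabilizer, and to show that $\phi$ is still large on them.

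The argument has three steps. Given a vector $w\in V_\fp$ of unit norm, we retract the set of self-dual lattices onto those containing $w$. In Section \ref{sec Hecke series}, we bound the value of an eigenfunction at a lattice by its $\ell^2$-mass on the rest of the fiber. This rests on a factorization of the Hecke series due to Murase and Sugano \cite{MS94}, and it requires that $w^\perp$ have smaller Witt index than $V_\fp$. In Section \ref{sec second neighbors}, we prove an averaged inequality with no condition on $w$, by counting paths of length two in Kneser's neighbor graph. In Section \ref{sec returns}, we show that the rational isometries of small height that almost fix a given point have a common fixed vector. Diophantine arguments of this kind go back to \cite{BL03,SV19,Mar14}. The fibers above this vector give well separated points of $Y$, and $\phi$ cannot be large at many such points.

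We do not determine the true exponent, and we have not tried to optimize the constants in $\delta_n$. We also leave aside the non-compact quotients and the arithmetic lattices in odd dimension that do not come from quadratic forms.

In Section \ref{sec application}, we deduce a power saving over the $L^p$-bounds of Sogge \cite{Sog88} above the critical exponent. For general eigenfunctions in non-positive curvature, Hassell and Tacy \cite{HT15} obtained a logarithmic saving in this range.

\begin{theorem}\label{thm Lp}
Let $p_c=2(n+1)/(n-1)$ and $p>p_c$. For $\phi$ as in Theorem \ref{thm main}, we have
$$\|\phi\|_p\ll t^{\frac{n-1}2-\frac np-\delta_n\left(1-\frac{p_c}p\right)}.$$
\end{theorem}

\subsection{Notations}
The bilinear form of a quadratic space is $\ip\cdot\cdot$ and the inner product of a Hilbert space is $(\cdot,\cdot)$. The dual of a lattice $A$ is $A^*$ and the norm of an ideal $\fa$ is $\Nm\fa$. We write $d$ for the distance on $\XX$ and on $Y$; it is infinite between different components. A family of points is \emph{$\eta$-separated} if any two of its members are at distance at least $\eta$. By \eqref{eq local bound}, we may always assume that $t$ is large.

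\section{Elementary properties}

\subsection{Self-dual lattices}\label{sec lattices}
Here and in Sections \ref{sec Hecke series} and \ref{sec second neighbors}, we work over a non-archimedean local field with ring of integers $\fo$, uniformizer $\varpi$ and residue field $\FF_q$, with $q$ odd. Let $V$ be a quadratic space of dimension $N\geq3$ whose set $\cL=\cL(V)$ of self-dual lattices is non-empty. All self-dual lattices have the same volume, and an integral lattice of this volume is self-dual. In particular $\ell(L,M)=\ell(M,L)$. We write
$$T_j\phi(L)=\sum_{\ell(L,M)=j}\phi(M).$$

Two lattices with $\ell(L,M)=1$ are \emph{neighbors}. By Kneser's construction \cite{Kne57}, the neighbors of $L$ correspond bijectively to the isotropic lines of $L/\varpi L$. If the line is spanned by the reduction of an isotropic vector $y\in L$, the neighbor is
$$L_y=\{z\in L\mid\ip zy\in\varpi\fo\}+\fo\varpi^{-1}y.$$
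The first summand is $L\cap L_y$, and it determines $L_y$.

\begin{lemma}\label{lem neighbors}\ 
\begin{enumerate}
\item Let $M,M'$ be distinct neighbors of $L$. Then $L\subseteq M+M'$ and $\ell(M,M')=2$. The module $M/(M\cap M')$ is isomorphic to $\FF_q^2$ if the lines of $M$ and $M'$ in $L/\varpi L$ are orthogonal, and it is cyclic otherwise.
\item Let $\ell(M,M')=2$. Then $M$ and $M'$ have one common neighbor if $M/(M\cap M')$ is cyclic, and $q+1$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $M=L_y$ and $M'=L_{y'}$. The modules $L\cap M$ and $L\cap M'$ are distinct and maximal in $L$, so they generate $L$. Hence $M+M'=L+\fo\varpi^{-1}y+\fo\varpi^{-1}y'$. This has length $2$ over $L$, and therefore also over $M'$. Finally, $\varpi M\subseteq M'$ if and only if $y\in M'$, that is, $\ip y{y'}\in\varpi\fo$.

(2) By (1) and duality, a common neighbor contains $M\cap M'$. So it is determined by a module $A$ lying strictly between $M\cap M'$ and $M$, namely its intersection with $M$. Conversely, given such an $A$, the lattice $L=A+(A^*\cap M')$ is integral. Since $M\subseteq A^*\subseteq M+M'$, the module $A^*\cap M'$ has length $1$ over $M\cap M'$. So $L$ has length $1$ over $A$. It is thus self-dual and a common neighbor, with $L\cap M=A$. There are $1$ or $q+1$ choices for $A$, as stated.
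\end{proof}

\begin{definition}
Fix $w\in V$ with $\ip ww\in\fo^\times$. The \emph{depth} of $M\in\cL$ is the least $i\geq0$ with $\varpi^iw\in M$. Equivalently, $\ip Mw=\varpi^{-i}\fo$. Let $\cL_i$ be the set of lattices of depth $i$. We put
$$M^\circ=\{z\in M\mid\ip zw\in\fo\},\qquad\pi(M)=M^\circ+\fo w,$$
and $\Lambda_i(L)=\{M\in\cL_i\mid\pi(M)=L\}$ for $L\in\cL_0$.
\end{definition}

An isometry fixing $w$ preserves the depth and commutes with $\pi$. Every $L\in\cL_0$ splits as $\fo w\perp(L\cap w^\perp)$. This identifies $\cL_0$ with $\cL(w^\perp)$ and preserves $\ell$.

\begin{lemma}\label{lem retraction}
Let $L\in\cL_0$.
\begin{enumerate}
\item For $M\in\cL_i$, we have $\pi(M)\in\cL_0$ and $\ell(L,M)=\ell(L,\pi(M))+i$.
\item Let $i\geq1$. For $M\in\Lambda_i(L)$, the module $L/(L\cap M)$ is cyclic. The set $\Lambda_i(L)$ is in bijection with the solutions of
\begin{equation}\label{eq congruence}
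\ip uu\equiv-\ip ww\pmod{\varpi^i},\qquad u\in(L\cap w^\perp)/\varpi^i(L\cap w^\perp).
\end{equation}
For $i=1$, the solution $u$ gives the neighbor with line $\FF_q(w+u)$. Moreover
$$\tfrac23q^{i(N-2)}\leq|\Lambda_i(L)|\leq\tfrac43q^{i(N-2)}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lattice $\pi(M)$ is integral, and both $M/M^\circ$ and $\pi(M)/M^\circ$ are cyclic of length $i$. So $\pi(M)$ is self-dual. Since $w\in L$, we have $L\cap M=L\cap M^\circ$ and $L\cap\pi(M)=(L\cap M^\circ)+\fo w$. The second module has length $i$ over the first, which gives the formula.

(2) Let $M\in\Lambda_i(L)$. Then $L\cap M=M^\circ$, so $L/(L\cap M)$ is cyclic. Choose $y\in\varpi^iM$ with $\ip yw=\ip ww$. Then $y\in L$, so $y=w+u$ with $u\in L\cap w^\perp$, and $\ip yy\in\varpi^{2i}\fo$. Comparing lengths gives
\begin{equation}\label{eq cyclic neighbor}
M=\{z\in L\mid\ip zy\in\varpi^i\fo\}+\fo\varpi^{-i}y.
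\end{equation}
The lattice $L+M=L+\fo\varpi^{-i}y$ determines $u$ modulo $\varpi^i$. In turn, this class determines $M$. Indeed, if $y+\varpi^iz$ with $z\in L$ also has norm in $\varpi^{2i}\fo$, then $\ip zy\in\varpi^i\fo$.

By Hensel's lemma, every solution of \eqref{eq congruence} lifts to a vector $u$ such that $y=w+u$ is isotropic. Then \eqref{eq cyclic neighbor} defines a self-dual lattice of depth $i$ with $\ell(L,M)\leq i$. It lies in $\Lambda_i(L)$ by (1). Hensel's lemma also gives $|\Lambda_i(L)|=q^{(i-1)(N-2)}|\Lambda_1(L)|$. Finally, a non-degenerate form in $m\geq2$ variables over $\FF_q$ takes each non-zero value $q^{m-1}\pm q^{\lfloor(m-1)/2\rfloor}$ times. We apply this with $m=N-1$.
\end{proof}

\subsection{Values at separated points}\label{sec sieve}
We return to the global setting. After enlarging $S$ and shrinking $K_S$, we may assume that $G(F)$ acts freely on $\XX\times G(\Af)/K$. Then $Y$ is a compact manifold. Choose $0<r_0<1$ such that
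\begin{equation}\label{eq injectivity}
\gamma g=g,\quad d(\gamma x,x)\leq10r_0\quad\Longrightarrow\quad\gamma=1
\end{equation}
for all $\gamma\in G(F)$, $x\in\XX$ and $g\in G(\Af)/K$.

Let $\chi\geq0$ be an even Schwartz function with $\chi(0)=1$ and Fourier transform supported in $(-r_0,r_0)$. The operator
$$\cA=\frac{\chi(\sqrt{-\Delta}-t)+\chi(\sqrt{-\Delta}+t)}{1+\chi(2t)}$$
is positive on $L^2(Y)$ and fixes $\phi$. Therefore
\begin{equation}\label{eq positivity}
|(\phi,\mu)|^2\leq(\cA\mu,\mu)\qquad\text{for all }\mu\in L^2(Y).
\end{equation}
By finite propagation speed, the kernel of $\cA$ has the form $\kappa(d(y,z))$ with $\kappa$ supported in $[0,r_0]$. It satisfies the standard estimate \cite[Chapters 4 and 5]{Sog17}
\begin{equation}\label{eq kernel}
\kappa(r)\ll t^{n-1}(1+tr)^{-(n-1)/2}.
\end{equation}

Let $B=B(x_0,\rho)\subseteq\XX$ be a ball with $1/t\leq\rho\leq r_0$. Each $B\times\{g\}$ embeds isometrically in $Y$. So the operator $\cA_B$ on $L^2(B)$ with kernel $\kappa(d(y,z))$ is positive. We define a Hilbert norm on $L^2(B)$ by
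$$\|\psi\|_B^2=\bigl((\cA_B+t^{-1})^{-1}\psi,\psi\bigr).$$
It is invariant under the isometries of $\XX$ that fix $x_0$. We write $\Phi(g)$ for the restriction of $\phi(\cdot,g)$ to $B$.

\begin{lemma}\label{lem sieve}\ 
\begin{enumerate}
\item If $d(x,x_0)+1/t\leq\rho$, then $|\phi(x,g)|^2\ll t^{n-1}\|\Phi(g)\|_B^2$.
\item If the points $[x_0,g_1],\dots,[x_0,g_J]$ are $\eta$-separated with $\eta\geq4\rho$, then
$$\sum_{j=1}^J\|\Phi(g_j)\|_B^2\ll1+\frac{J(t\rho)^n}{(t\eta)^{(n-1)/2}}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mu$ be the indicator function of $B(x,c/t)$ divided by its volume, where $c>0$ is a small constant. By the mean value property, $(\Phi(g),\mu)=\omega\phi(x,g)$. Here $\omega=1+O(c^2)$ is the mean on this ball of the radial eigenfunction with value $1$ at $x$. By Cauchy--Schwarz and \eqref{eq kernel},
$$|(\Phi(g),\mu)|^2\leq\|\Phi(g)\|_B^2\,\bigl((\cA_B+t^{-1})\mu,\mu\bigr)\ll\|\Phi(g)\|_B^2\bigl(t^{n-1}\|\mu\|_1^2+t^{-1}\|\mu\|_2^2\bigr).$$
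We conclude with $\|\mu\|_1=1$ and $\|\mu\|_2^2\ll t^n$.

(2) Let $\Sigma$ be the sum and $\Theta=J(t\rho)^n(t\eta)^{-(n-1)/2}$. Put $\mu_j=(\cA_B+t^{-1})^{-1}\Phi(g_j)$. Let $\mu$ be the function on $Y$ equal to $\mu_j$ on $B\times\{g_j\}$ and to $0$ elsewhere. Then
$$\Sigma=(\phi,\mu)=\sum_j\bigl((\cA_B+t^{-1})\mu_j,\mu_j\bigr).$$
Points of different balls are at distance at least $\eta/2$, and $(\sum_j\|\mu_j\|_1)^2\ll J\rho^n\sum_j\|\mu_j\|_2^2$. So \eqref{eq positivity} and \eqref{eq kernel} give
\[\Sigma^2\leq\sum_j(\cA_B\mu_j,\mu_j)+O\Bigl(\Theta t^{-1}\sum_j\|\mu_j\|_2^2\Bigr)\ll(1+\Theta)\Sigma.\qedhere\]
\end{proof}

\section{Hecke series argument}\label{sec Hecke series}
We use the local notation of Section \ref{sec lattices}. The aim of this section is Proposition \ref{pro pointwise}. The starting point is the rationality of the Hecke series of an orthogonal group.

\begin{theorem}[{\cite[\S1]{MS94}, see also \cite{Shi04}}]\label{thm Hecke series}
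Let $V$ have dimension $N\geq2$ and Witt index $\nu$, and suppose that $\cL(V)\neq\emptyset$. As formal power series with coefficients in the spherical Hecke algebra,
$$Z_V(z):=\sum_{j\geq0}T_jz^j=\frac{\prod_{i=0}^{\nu-1}(1-q^{2i}z^2)}{Q_V(q^{(N-2)/2}z)},$$
where the Satake transform of $Q_V(X)$ is $\prod_{i=1}^\nu(1-\alpha_iX)(1-\alpha_i^{-1}X)$.
\end{theorem}

We only use the following properties of $Q_V$. It has degree $2\nu$ and constant term $1$, its coefficients are polynomials in the $T_j$, and the coefficients of $X^i$ and $X^{2\nu-i}$ are equal. For a complex polynomial $Q=\sum_iQ_iX^i$, we write $\|Q\|=\sum_i|Q_i|$.

\begin{lemma}\label{lem polynomials}
For each $\nu\geq1$ there are $c,q_0>0$ with the following property. Let $q\geq q_0$ and $\varepsilon\in\{1,q^{-1}\}$. Let $Q$ and $R$ be complex polynomials of degree at most $2\nu$ and $2\nu-2$ such that
$$Q_{\nu+k}=Q_{\nu-k}\quad(1\leq k\leq\nu),\qquad R_{\nu-1+k}=q^{-k}R_{\nu-1-k}\quad(1\leq k\leq\nu-1).$$
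Then $\|Q-(1-\varepsilon X^2)R\|\geq c\|Q\|$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such data with $q\to\infty$, $\|Q\|=1$ and $\|Q-(1-\varepsilon X^2)R\|\to0$. Solving for the coefficients of $R$ in increasing order, we see that they stay bounded. Along a subsequence, we get in the limit
$$Q=(1-\varepsilon X^2)R,\qquad\|Q\|=1,\qquad\varepsilon\in\{0,1\},\qquad\deg R\leq\nu-1.$$
If $\varepsilon=0$, then $\deg Q\leq\nu-1$, and the symmetry of $Q$ gives $Q=0$. If $\varepsilon=1$, then $\deg Q\leq\nu+1$, and the symmetry gives $Q=X^{\nu-1}(a+bX+aX^2)$. Since $Q(1)=Q(-1)=0$, we have $a=b=0$. Both cases contradict $\|Q\|=1$.
\end{proof}

\begin{proposition}\label{pro pointwise}
Suppose that $V$ has Witt index $\nu=\lfloor N/2\rfloor$, that $w^\perp$ has Witt index $\nu-1$, and that $q$ is large in terms of $N$. Let $\phi:\cL\to\CC$ be an eigenfunction of all $T_j$. Then for every $L\in\cL_0$,
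$$|\phi(L)|^2\ll_N\sum_{i=1}^{2\nu}\ \sum_{M\in\Lambda_i(L)}|\phi(M)|^2.$$
\end{proposition}

\begin{proof}
We may assume that $\phi(L)=1$. For $L'\in\cL_0$, put $f_i(L')=\sum_{M\in\Lambda_i(L')}\phi(M)$. In particular, $f_0$ is the restriction of $\phi$ to $\cL_0$. By Lemma \ref{lem retraction} (1), we have on $\cL_0=\cL(w^\perp)$ the identity
$$Z_V(z)\phi=Z_{w^\perp}(z)\sum_{i\geq0}f_iz^i.$$
The left-hand side is $f_0$ times a scalar power series. We multiply by $Z_{w^\perp}(z)^{-1}$, apply Theorem \ref{thm Hecke series} to $V$ and to $w^\perp$, and evaluate at $L$. With $X=q^{(N-2)/2}z$ and $b_i=q^{-i(N-2)/2}f_i(L)$, we get
\begin{equation}\label{eq factorization}
Q(X)\sum_{i\geq0}b_iX^i=(1-q^{2\nu-N}X^2)R(X).
\end{equation}
Here $Q(X)$ is the eigenvalue of $Q_V(X)$ on $\phi$, and $R(X)=\bigl(Q_{w^\perp}(q^{-1/2}X)f_0\bigr)(L)$.

The polynomials $Q$ and $R$ satisfy the hypotheses of Lemma \ref{lem polynomials} with $\varepsilon=q^{2\nu-N}$. Since $b_0=1$, Equation \eqref{eq factorization} shows that $(1-\varepsilon X^2)R-Q$ is the truncation of $Q\sum_{i=1}^{2\nu}b_iX^i$ in degree $2\nu$. Hence
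$$c\|Q\|\leq\|Q\|\sum_{i=1}^{2\nu}|b_i|.$$
We have $Q\neq0$, and $|b_i|^2\leq\frac43\sum_{M\in\Lambda_i(L)}|\phi(M)|^2$ by Cauchy--Schwarz and Lemma \ref{lem retraction} (2). The proposition follows.
\end{proof}

\begin{remark}
If $N$ is even and $V$ is split, the condition on $w^\perp$ always holds. If $N$ is odd, it holds for exactly one of the two square classes of $\ip ww$.
\end{remark}

\section{Neighbors of neighbors}\label{sec second neighbors}
We now remove the condition on $w^\perp$, at the price of averaging over $\cL_0$. We first need a bound for a character sum on a finite quadric.

\begin{lemma}\label{lem finite quadric}
Let $U$ be a non-degenerate quadratic space of dimension $m$ over $\FF_q$ and let $c\in\FF_q^\times$. Let $z_l$ be vectors in a Hilbert space, indexed by distinct lines $l\subseteq U$. Then
$$\sum_{\ip uu=c}\Bigl\|\sum_l(q\mathbf 1_{u\perp l}-1)z_l\Bigr\|^2\leq2q^m\sum_l\|z_l\|^2.$$
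\end{lemma}

\begin{proof}
Let $\Psi(u)$ be the inner sum and let $\psi$ be a non-trivial additive character of $\FF_q$. Then
$$\Psi(u)=\sum_l\sum_{0\neq a\in l}\psi(\ip ua)z_l.$$
By Parseval's identity, $\sum_{u\in U}\|\Psi(u)\|^2=q^m(q-1)\sum_l\|z_l\|^2$. The function $\Psi$ is constant on the $q-1$ non-zero points of any line, and at most two of these points satisfy $\ip uu=c$.
\end{proof}

\begin{proposition}\label{pro averaged}
Let $\Gamma$ be a group of isometries fixing $w$ that acts freely on $\cL_0$ with finitely many orbits. Let $\cH$ be a unitary representation of $\Gamma$, and let $\Phi:\cL\to\cH$ be an equivariant function with $T_1\Phi=\tau\Phi$ for some $\tau\in\RR$. Put $m_i=\sum_{M\in\Gamma\bs\cL_i}\|\Phi(M)\|^2$. Then
$$m_0\ll m_1+m_2,$$
with an absolute implicit constant.
\end{proposition}

\begin{proof}
For equivariant functions $f,f':\cL_0\to\cH$, put $(f,f')=\sum_{L\in\Gamma\bs\cL_0}(f(L),f'(L))$. We write $L'\sim L$ if $L'$ and $L$ are neighbors and both lie in $\cL_0$. The operator $T'f(L)=\sum_{L'\sim L}f(L')$ is self-adjoint. The lattices $L'\sim L$ correspond to the isotropic lines of $L/\varpi L$ orthogonal to $w$, so there are at most $3q^{N-3}$ of them.

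Let $f_i(L)=\sum_{M\in\Lambda_i(L)}\Phi(M)$. By Lemma \ref{lem retraction} (1), the neighbors of $L\in\cL_0$ outside $\cL_0$ are the elements of $\Lambda_1(L)$. Hence
\begin{equation}\label{eq first relation}
(\tau-T')f_0=f_1.
\end{equation}
Next, we sum the eigenvalue equation over $\Lambda_1(L)$. This gives $\tau f_1(L)=\sum_Mc(M)\Phi(M)$, where $c(M)$ is the number of neighbors of $M$ in $\Lambda_1(L)$. Clearly $c(L)=|\Lambda_1(L)|$. By Lemma \ref{lem neighbors} (1), any other $M$ that occurs has $\ell(L,M)=2$. We distinguish three cases according to its depth.

\emph{Depth $0$.} A lattice of depth $1$ has only one neighbor in $\cL_0$, namely its image under $\pi$. So $c(M)=0$.

\emph{Depth $2$.} Here $M\in\Lambda_2(L)$, and $L/(L\cap M)$ is cyclic. The unique common neighbor of $L$ and $M$ is not in $\cL_0$, by Lemma \ref{lem retraction} (1). So $c(M)=1$.

\emph{Depth $1$.} Here $M\in\Lambda_1(L')$ with $L'\sim L$, and $L'$ is the only common neighbor of $L$ and $M$ in $\cL_0$. Let $l_L$ and $\FF_q(w+u_M)$ be the lines of $L$ and $M$ in $L'/\varpi L'$, as in Lemma \ref{lem retraction} (2). Recall that $w\perp l_L$. By Lemma \ref{lem neighbors}, $c(M)=q$ if $u_M\perp l_L$, and $c(M)=0$ otherwise.

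Collecting the three cases, we obtain
\begin{equation}\label{eq second relation}
(\tau-T')f_1(L)=|\Lambda_1(L)|f_0(L)+f_2(L)+E(L),
\end{equation}
where
$$E(L)=\sum_{L'\sim L}\ \sum_{M\in\Lambda_1(L')}(q\mathbf 1_{u_M\perp l_L}-1)\Phi(M).$$
We take the inner product of \eqref{eq second relation} with $f_0$. By self-adjointness and \eqref{eq first relation}, the left-hand side gives $\|f_1\|^2$. Therefore
\begin{equation}\label{eq mass identity}
\tfrac23q^{N-2}m_0\leq\|f_1\|^2+|(f_2,f_0)|+|(E,f_0)|.
\end{equation}
By Cauchy--Schwarz, $\|f_i\|^2\leq\frac43q^{i(N-2)}m_i$. In the last term, we sum over $L'$ modulo $\Gamma$ instead of $L$:
$$(E,f_0)=\sum_{L'\in\Gamma\bs\cL_0}\ \sum_{M\in\Lambda_1(L')}\Bigl(\Phi(M),\sum_{L\sim L'}(q\mathbf 1_{u_M\perp l_L}-1)\Phi(L)\Bigr).$$
Cauchy--Schwarz and Lemma \ref{lem finite quadric} with $m=N-1$ give
$$|(E,f_0)|^2\leq m_1\cdot2q^{N-1}\sum_{L'\in\Gamma\bs\cL_0}\ \sum_{L\sim L'}\|\Phi(L)\|^2\leq6q^{2N-4}m_0m_1.$$
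So \eqref{eq mass identity} implies $m_0\ll m_1+\sqrt{m_0m_2}+\sqrt{m_0m_1}$, and the proposition follows.
\end{proof}

\section{Rational points and Hecke returns}\label{sec returns}
In this section, we combine the local inequalities with Lemma \ref{lem sieve} to prove Theorem \ref{thm main}. We keep the assumptions of Section \ref{sec sieve}. Enlarging $S$ and shrinking $K_S$ at the outset, we may also assume the following.
\begin{enumerate}
\item The lattice $L$ is integral, has an $\cO$-basis $e_1,\dots,e_N$ and is stabilized by $K$. So each $g\in G(\Af)/K$ defines a lattice $gL\subseteq V$.
\item Every point of $Y$ is of the form $[x,g]$, with $x$ in a fixed compact set $\Omega$ and $g$ in a fixed finite set $\cG$. For $g\in\cG$ and $\fp\notin S$, we have $g_\fp=L_\fp$.
\end{enumerate}
Fix an integer $c_0\geq1$ with $c_0gL\subseteq L$ and $c_0L\subseteq gL$ for all $g\in\cG$.

Let $\nu=\lfloor N/2\rfloor$. Let $P$ be a fixed positive power of $t$. We denote by $\cP$ the set of primes $\fp\notin S$ with $P<\Nm\fp\leq2P$ such that $V_\fp$ has Witt index $\nu$. The last condition is automatic for odd $N$. For even $N$, it says that $\fp$ splits in a fixed extension of degree at most $2$. Hence $|\cP|\asymp P/\log P$.

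We call a number, a vector or a matrix over $F$ \emph{bounded} if all the real conjugates of its coordinates are $O(1)$.

\begin{lemma}\label{lem Liouville}
Let $\fa\subseteq\cO$ be a non-zero ideal. There are $O(\Nm\fa)$ bounded elements in $\fa^{-1}$. If $\xi\neq0$ is one of them, then $|\xi|\gg1/\Nm\fa$. If moreover $\Nm\fa\leq P^{O(1)}$, then all but $O(1)$ primes $\fp\in\cP$ satisfy $\fp\nmid\fa$ and $\xi\in\cO_\fp^\times$.
\end{lemma}

\begin{proof}
Each coset of $\cO$ contains $O(1)$ bounded elements. The ideal $\xi\fa$ is integral and $1\leq\Nm(\xi\fa)\ll|\xi|\Nm\fa$. Finally, an integral ideal of norm at most $P^{O(1)}$ has $O(1)$ prime divisors in $\cP$.
\end{proof}

\subsection{Points close to a rational point}
Let $v\in V$ be a non-zero bounded vector such that $\RR v$ meets $\XX$ at a point $x_0$. Let $H$ be the stabilizer of $v$ in $G(F)$. It fixes $x_0$, so it acts freely on $G(\Af)/K$. For a non-zero ideal $\fb\subseteq\cO$, it preserves the set
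$$\cC(\fb)=\{g\in G(\Af)/K\mid\fb v\subseteq gL\}.$$

\begin{lemma}\label{lem rational points}
The group $H$ has $O((\Nm\fb)^N)$ orbits on $\cC(\fb)$. If $g$ and $g'$ lie in different orbits, then $d([x_0,g],[x_0,g'])\gg1/\Nm\fb$.
\end{lemma}

\begin{proof}
For $g\in\cC(\fb)$, choose $\gamma\in G(F)$ with $\gamma x_0\in\Omega$ and $\gamma g\in\cG$. Then $\gamma v\in(c_0\fb)^{-1}L$. This vector is bounded, because it equals $\pm|\ip vv|^{1/2}\gamma x_0$ in $V_\RR$ and $V$ is definite at the other real places. The pair $(\gamma v,\gamma g)$ determines the orbit $Hg$. So the first claim follows from Lemma \ref{lem Liouville}.

Suppose that $s=d([x_0,g],[x_0,g'])\leq1$. There is $\gamma'\in G(F)$ with $\gamma'g'=\gamma g$ and $d(\gamma'x_0,\gamma x_0)=s$. The vector $\gamma v-\gamma'v$ is bounded, lies in $(c_0\fb)^{-1}L$ and has size $O(s)$ in $V_\RR$. It is non-zero if $Hg\neq Hg'$. Lemma \ref{lem Liouville} then gives $s\gg1/\Nm\fb$.
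\end{proof}

\begin{proposition}\label{pro rational}
Let $g\in\cG\cap\cC(\fb)$, where $\Nm\fb\leq h\leq P^{O(1)}$. Let $x\in\XX$ and suppose that
$$d(x,x_0)+1/t\leq\rho\leq c(hP^4)^{-1}$$
for a small enough constant $c>0$. Then
$$|\phi(x,g)|^2\ll t^{n-1}\frac{\log P}P\left(1+h^NP^{2n-1}(t\rho)^n\Bigl(\frac{hP^4}t\Bigr)^{(n-1)/2}\right).$$
\end{proposition}

\begin{proof}
Let $B=B(x_0,\rho)$ and let $\Phi$ be as in Section \ref{sec sieve}. The group $H$ acts unitarily on $(L^2(B),\|\cdot\|_B)$, and $\Phi$ is equivariant. For an $H$-stable set $\cC$, write $m(\cC)=\sum_{g'\in H\bs\cC}\|\Phi(g')\|_B^2$.

We have $0\neq\ip vv\in(c_0\fb)^{-2}$. By Lemma \ref{lem Liouville}, we can remove $O(1)$ primes from $\cP$ so that $\fp\nmid\fb$ and $\ip vv\in\cO_\fp^\times$ for the remaining ones. For such a prime, we use Section \ref{sec lattices} with $w=v$. We have
$$\cC(\fb)=\cC'\times\cL_0,\qquad\cC_\fp:=\cC(\fb\fp^2)\setminus\cC(\fb)=\cC'\times(\cL_1\cup\cL_2),$$
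where $\cC'$ is the set of admissible components away from $\fp$. For each $H$-orbit in $\cC'$, we choose a representative and apply Proposition \ref{pro averaged} to its stabilizer $\Gamma\subseteq H$. Summing over these orbits gives
\begin{equation}\label{eq propagation}
m(\cC(\fb))\ll m(\cC_\fp).
\end{equation}

The sets $\cC_\fp$ are pairwise disjoint, since an element of $\cC_\fp$ has positive depth at $\fp$ and depth $0$ at the other primes of $\cP$. By Lemmas \ref{lem retraction} and \ref{lem rational points}, their union has $J\ll h^NP^{2(n-1)+1}$ orbits. Any two elements of this union lie in a common set $\cC(\fb\fp^2\fp'^2)$. So the $J$ corresponding points of $Y$ are $\eta$-separated with $\eta\asymp(hP^4)^{-1}$. By Lemma \ref{lem sieve} (1) and \eqref{eq propagation},
$$|\phi(x,g)|^2\ll t^{n-1}m(\cC(\fb))\ll\frac{t^{n-1}}{|\cP|}\sum_{\fp\in\cP}m(\cC_\fp).$$
We conclude with Lemma \ref{lem sieve} (2).
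\end{proof}

We can now prove part (2) of Theorem \ref{thm main}. For a fixed rational point, we take $x=x_0$, $h=O(1)$, $\rho=1/t$ and $P=t^{1/10}$. The parenthesis in Proposition \ref{pro rational} is $O(1+P^{2n-1-3(n-1)})=O(1)$, since $n\geq2$. This gives the stated bound.

\subsection{Arbitrary points}
We turn to part (1). Let $x\in\Omega$ and $g\in\cG$. We define $P$, $D$ and $\eta$ by
$$t=P^a,\qquad a=\frac1{2\delta_n}-1,\qquad D=P^{4\nu},\qquad\eta=\frac{P^{4\nu+2}}t.$$
It is enough to show that
\begin{equation}\label{eq goal}
|\phi(x,g)|^2\ll t^{n-1}\frac{\log P}P,
\end{equation}
since $P^{-1}\log P\ll t^{-1/(a+1)}=t^{-2\delta_n}$. For both parities of $n$, we have $a\geq2N^2+4N+1$ and $4\nu\leq2N$. Hence
\begin{equation}\label{eq eta small}
\eta D^N\leq P^{2N^2+2N+2-a}\leq P^{-1}.
\end{equation}

Let $\cR$ be the set of $\gamma\in G(F)$ such that $d(\gamma x,x)\leq\eta$ and
\begin{equation}\label{eq denominator}
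c_0^2(\fp\fp')^{2\nu}\gamma L\subseteq L\qquad\text{for some }\fp,\fp'\in\cP.
\end{equation}
Let $W\subseteq V$ be the subspace of vectors fixed by all elements of $\cR$.

\begin{lemma}\label{lem returns}
For $t$ large, the following holds.
\begin{enumerate}
\item We have $W\neq0$.
\item For all but $O(1)$ primes $\fp\in\cP$, the lattice $L_\fp\cap W_\fp$ is self-dual in $W_\fp$.
\item If $\dim W=1$, there are a non-zero bounded vector $v\in W$, an ideal $\fa\subseteq\cO$ and a point $x_0\in\RR v\cap\XX$ with
$$\fa v\subseteq L,\qquad\Nm\fa\ll D^n,\qquad d(x,x_0)\ll\eta D^n.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\cR$ are bounded. The space $W^\perp$ is the sum of the spaces $(\gamma-1)V$ for $\gamma\in\cR$. So it has a basis $u_1,\dots,u_r$ of bounded vectors of the form $u_i=(\gamma_i-1)e_{k_i}$. By \eqref{eq denominator}, $\fa_iu_i\subseteq L$ for an integral ideal with $\Nm\fa_i\ll D$. Put $\fa=\fa_1\cdots\fa_r$. The matrix $C=(\ip{u_i}{e_j})$ has size $r$ by $N$, rank $r$ and kernel $W$. It is bounded, and its minors of size $r$ lie in $\fa^{-1}$. Moreover,
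$$\ip{u_i}x=\ip{e_{k_i}}{\gamma_i^{-1}x-x}\ll\eta,$$
that is, $Cx=O(\eta)$.

(1) If $r=N$, then $\det C\ll\eta$, because $x$ has Euclidean length $\gg1$. Lemma \ref{lem Liouville} gives $|\det C|\gg D^{-N}$. This contradicts \eqref{eq eta small}.

(2) Since $V$ is anisotropic, the Gram determinant $\det(\ip{u_i}{u_j})$ is a non-zero bounded element of $\fa^{-2}$. For all but $O(1)$ primes $\fp\in\cP$, the $u_i$ lie in $L_\fp$ and this determinant is a unit. Then the $u_i$ span an orthogonal direct summand of $L_\fp$. Its complement $L_\fp\cap W_\fp$ is self-dual.

(3) Here $r=n$. Let $v$ be the vector of signed maximal minors of $C$. It spans $W$, it is bounded and it lies in $\fa^{-1}L$. By Lemma \ref{lem Liouville}, its Euclidean length is $\gg D^{-n}$. This length is the product of the $n$ singular values of $C$, each of which is $O(1)$. So each of them is $\gg D^{-n}$, and the Euclidean distance from $x$ to $\RR v$ is $O(\eta D^n)$. This is small by \eqref{eq eta small}. We obtain $x_0$ by rescaling the nearest point of $\RR v$.
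\end{proof}

Suppose now that $n$ is odd or that $\dim W\geq2$. We remove from $\cP$ the exceptional primes of Lemma \ref{lem returns} (2). A non-zero self-dual lattice contains a vector of unit norm, and one of rank at least $2$ represents every unit. By the remark after Proposition \ref{pro pointwise}, we can therefore choose for each $\fp\in\cP$ a vector $w_\fp\in L_\fp\cap W_\fp$ of unit norm such that $w_\fp^\perp$ has Witt index $\nu-1$. Let $\Lambda_\fp$ be the union of the sets $\Lambda_i(L_\fp)$ attached to $w_\fp$, for $1\leq i\leq2\nu$. Proposition \ref{pro pointwise} gives
\begin{equation}\label{eq pointwise global}
|\phi(x,g)|^2\ll\sum_{M\in\Lambda_\fp}|\phi(x,g[M])|^2.
\end{equation}

\emph{Claim}: the points $[x,g[M]]$, for $\fp\in\cP$ and $M\in\Lambda_\fp$, are $\eta$-separated.

\emph{Proof of Claim}: let $M\in\Lambda_\fp$ and $M'\in\Lambda_{\fp'}$. Suppose that $\gamma g[M']=g[M]$ and $d(\gamma x,x)\leq\eta$ for some $\gamma\in G(F)$. Since $\ell(L_\fp,M)$ and $\ell(L_{\fp'},M')$ are at most $2\nu$, the element $\gamma$ satisfies \eqref{eq denominator}. So $\gamma\in\cR$, and $\gamma$ fixes $w_\fp$. If $\fp\neq\fp'$, then $\gamma L_\fp=M$, which is impossible because $\gamma$ preserves the depth. So $\fp=\fp'$ and $\gamma M'=M$. Applying $\pi$, we get $\gamma L_\fp=L_\fp$, and hence $\gamma g=g$. By \eqref{eq injectivity}, $\gamma=1$ and $M=M'$. This proves the claim.

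The number of these points is
$$J\ll P^{2\nu(n-1)+1}\leq(t\eta)^{(n-1)/2}.$$
We sum \eqref{eq pointwise global} over $\fp\in\cP$ and apply both parts of Lemma \ref{lem sieve} with $x_0=x$ and $\rho=1/t$. We get $|\cP|\,|\phi(x,g)|^2\ll t^{n-1}$, which is \eqref{eq goal}. In particular, Theorem \ref{thm main} is proved for odd $n$.

\subsection{The case of even $n$}
It remains to treat even $n$ with $\dim W=1$. Here $D=P^{2n}$ and $a=10n^2+40n+39$. Let $v$, $\fa$ and $x_0$ be given by Lemma \ref{lem returns} (3), and put $\fb=c_0\fa$. Then $g\in\cC(\fb)$. We apply Proposition \ref{pro rational} with
$$h\asymp D^n=P^{2n^2},\qquad t\rho\asymp t\eta D^n=P^{2n^2+2n+2}.$$
The upper bound on $\rho$ holds because $a>4n^2+2n+6$. We have
$$h^NP^{2n-1}(t\rho)^n\ll P^{4n^3+4n^2+4n-1},\qquad\Bigl(\frac t{hP^4}\Bigr)^{(n-1)/2}\gg P^{(8n^2+40n+35)(n-1)/2}.$$
The second exponent exceeds the first by $(24n^2-13n-33)/2$, which is positive for $n\geq2$. So the parenthesis in Proposition \ref{pro rational} is $O(1)$, and \eqref{eq goal} holds. This completes the proof of Theorem \ref{thm main}.

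\section{Application}\label{sec application}
We end with the proof of Theorem \ref{thm Lp}. Sogge \cite{Sog88} showed that an $L^2$-normalized eigenfunction of frequency $t\geq1$ on a compact manifold of dimension $n$ satisfies $\|\phi\|_p\ll t^{(n-1)/2-n/p}$ for all $p\geq p_c$. We use this bound at $p=p_c$ and Theorem \ref{thm main} at $p=\infty$. For $p>p_c$, we obtain
$$\|\phi\|_p\leq\|\phi\|_{p_c}^{p_c/p}\|\phi\|_\infty^{1-p_c/p}\ll t^{\left(\frac{n-1}2-\frac n{p_c}\right)\frac{p_c}p+\left(\frac{n-1}2-\delta_n\right)\left(1-\frac{p_c}p\right)}=t^{\frac{n-1}2-\frac np-\delta_n\left(1-\frac{p_c}p\right)}.$$

\end{document}
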